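\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Isom}{\mathrm{Isom}}

\title{Algebraic Fibrations, Abelian Covers, and the Ergodic Dimension of Hyperbolic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
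Gaboriau \cite{Ga} introduced the ergodic dimension of a countable group, a measurable analogue of the geometric dimension. For lattices in $\Isom(\Hyp^n)$ it lies between $\lceil n/2\rceil$ and $n-1$. In this note, we show that it equals $\lceil n/2\rceil$ for every $n\neq 4$. We deduce this from a fibering theorem: for every $N$, the fundamental group of a closed arithmetic hyperbolic $n$-manifold of simplest type virtually maps onto $\Z^N$ with kernel of type $\FP_{\lfloor n/2\rfloor-1}$ over the integers. It also follows that, for $n\geq 5$, such a manifold virtually has an abelian cover with the homotopy type of a complex of dimension $\lceil n/2\rceil$. The proof rests on a vanishing theorem for all coabelian subgroups, which we derive from the odd-dimensional case of Chen's recent theorem \cite{Ch} on the $\F_p$-Singer conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

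\subsection{Ergodic Dimension and $\ell^2$-Betti Numbers}
The geometric dimension of a group $\Gamma$ is the least dimension of a contractible complex on which it acts freely. One can often do better if the complex is allowed to be random. Let $\Gamma$ act freely on a probability space $\Omega$, preserving the measure, and consider measurable $\Gamma$-equivariant families $(X_\omega)_{\omega\in\Omega}$ of contractible countable simplicial complexes. The \emph{ergodic dimension} of $\Gamma$ is the least dimension of such a family, over all such actions \cite{Ga}. It is invariant under measure equivalence, so all lattices in a given Lie group have the same ergodic dimension. The groups of ergodic dimension at most $1$ are the treeable groups. Lower bounds come from $\ell^2$-Betti numbers.

\begin{theorem}[\cite{Ga,GN}]\label{thm:lower}
Suppose that $\Gamma$ has ergodic dimension at most $m$. Then $b^{(2)}_j(\Gamma)=0$ for $j>m$. Moreover, if some subgroup of $\Gamma$ has $b_m^{(2)}\neq 0$, then $b_m^{(2)}(\Gamma)\neq 0$.
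\end{theorem}

Together with Dodziuk's computation \cite{Do} of the $\ell^2$-Betti numbers of hyperbolic manifolds, this shows that lattices in $\Isom(\Hyp^n)$ have ergodic dimension at least $\lceil n/2\rceil$. Non-uniform lattices give the upper bound $n-1$, and Conley--Gaboriau--Marks--Tucker-Drob \cite{CGMT} prove that bound for every free action of the fundamental group of a closed aspherical $n$-manifold, $n\geq 2$. The two bounds agree only for $n\leq 3$, and we know of no better ones in the literature. Our goal is to show that the lower bound is the right one.

\begin{theorem}[Theorem \ref{thm:ergdim}]\label{thm:A}
Let $n\geq 2$ and $n\neq 4$. Every lattice in $\Isom(\Hyp^n)$ has ergodic dimension $\lceil n/2\rceil$.
\end{theorem}

\begin{remark}
We do not settle the case $n=4$. There our construction gives a family of $2$-complexes which are acyclic over $\Z$, but which we cannot show to be simply connected.
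\end{remark}

\subsection{Algebraic Fibrations of Hyperbolic Manifolds}
Let $\Gamma$ be a residually finite rationally solvable (RFRS) group \cite{Ag} and let $\F$ be a field. By Jaikin-Zapirain \cite{JZ}, the group algebra $\F\Gamma$ has a canonical division ring of fractions $\D_\Gamma$, and $H_*(\Gamma;\D_\Gamma)$ plays the role of $\ell^2$-homology over $\F$. We will use the following case of the main theorem of a recent preprint of Chen. Its proof combines measure equivalence with a recent linear independence theorem of Goel for Dirichlet $L$-values.

\begin{theorem}[{\cite[Theorem~1.1]{Ch}}]\label{thm:chen}
Let $\Gamma$ be the fundamental group of a closed hyperbolic manifold of odd dimension, and suppose that $\Gamma$ is RFRS. Then $H_*(\Gamma;\D_\Gamma)=0$ for every field $\F$.
\end{theorem}

By Kielak \cite{Ki} and Fisher \cite{Fi}, vanishing of this kind produces virtual maps onto $\Z$ whose kernels have finiteness properties over $\F$. This falls short of Theorem \ref{thm:A} in two ways.

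First, the vanishing of Betti numbers gives no upper bound on ergodic dimension. The group $F_2^m\times\Z$ is acyclic over $\D_\Gamma$ for every field, yet it has ergodic dimension $m+1$ by Theorem \ref{thm:lower}. One also has to control subgroups of infinite index. We do this for the subgroups containing the commutator subgroup. In the next statement, ``standard'' refers to a list of properties (Setup \ref{setup}) which every cocompact arithmetic lattice of simplest type has virtually.

\begin{theorem}[Theorem \ref{thm:vanishing}]\label{thm:B}
Let $\Gamma\subset\Isom(\Hyp^n)$ be standard, and let $K$ be the kernel of any homomorphism $\Gamma\to\Z^r$. Then, over every prime field, $H_j(K;\D_K)=0$ for $j\leq\lfloor n/2\rfloor-1$.
\end{theorem}

Here is the idea. Think of $H_j(K;\D_K)$ as a coherent sheaf on a noncommutative torus of dimension $r$. The critical case is $n$ even and $j=n/2-1$. There the sheaf is generated by the homology of totally geodesic hypersurfaces, in a highly redundant way. By Theorem \ref{thm:chen}, each hypersurface contributes nothing at the generic point, and so it imposes an equation on the support. We show that hypersurfaces which are far apart impose independent equations, and $r+1$ of these have no common solution.

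The second issue is that contractibility is an integral notion. The element $2-t$ is invertible in $\F((t))$ and $\F((t^{-1}))$ for every field $\F$, but not in $\Z((t))$. As in the commutative theory of Bieri--Groves \cite{BiG}, the reason is a zero which is not a $p$-adic unit. Theorem \ref{thm:B} over $\Q$ and over $\F_p$ allows us to exclude such zeros, by means of a $p$-adic lift of the division ring. The outcome is the following.

\begin{theorem}[Theorem \ref{thm:fibering}]\label{thm:C}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, and let $N\geq 1$. Then a finite index subgroup of $\pi_1(M)$ maps onto $\Z^N$ with kernel of type $\FP_{\lfloor n/2\rfloor-1}(\Z)$.
\end{theorem}

For even $n$ the degree is optimal, since $b^{(2)}_{n/2}(M)\neq 0$. For $N=1$ and field coefficients the statement follows from \cite{Fi} and \cite{Ch}, and over $\Q$ it was observed by Llosa Isenrich--Martelli--Py \cite{LMP}. Integral finiteness properties are known for particular cusped manifolds of small dimension; see \cite{IMM,LMP,Gu}. In the complex hyperbolic case they were obtained by Llosa Isenrich--Py \cite{LP}, using holomorphic $1$-forms. We make no claim about finite presentability of the kernel, or about the degree $(n-1)/2$ when $n$ is odd.

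Theorem \ref{thm:A} follows from Theorem \ref{thm:C} with $N$ large, by playing Poincar\'e duality for $M$ against Poincar\'e duality for $\Z^N$. The same argument gives a real hyperbolic counterpart of the Andreotti--Frankel theorem on Stein manifolds.

\begin{corollary}[Corollary \ref{cor:cover}]
If $M$ is as in Theorem \ref{thm:C} and $n\geq 5$, then some finite cover of $M$ has a free abelian cover which is homotopy equivalent to a complex of dimension $\lceil n/2\rceil$.
\end{corollary}

Several of our tools come from earlier work. The passage from odd to even dimensions along hypersurfaces is due, for the group itself, to Okun--Schreve \cite{OS} and Avramidi--Okun--Schreve \cite{AOS}. The dimension theory of modules over crossed products with $\Z^r$ was developed by Brookes--Groves \cite{BrG}. Fisher \cite{Fi2} used Novikov cohomology to lower the cohomological dimension of a kernel by one, and \cite{CGMT} used one-ended forests to lower ergodic dimension by one.

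In \S 2, we fix notation and choose a family of hyperplanes. In \S 3, we recall the division rings and construct their $p$-adic lifts. In \S 4, we prove Theorem \ref{thm:B}, and in \S 5 we prove Theorem \ref{thm:C}. In \S 6, we give the applications to ergodic dimension and to abelian covers.

\section{Notation}
\begin{itemize}
\item For $n\geq 2$, we put $k=k(n):=\lfloor n/2\rfloor-1$ and $d:=\lceil n/2\rceil=n-k-1$.
\item The letter $\F$ denotes $\Q$ or $\F_p$.
\item For a torsion-free cocompact lattice $\Gamma\subset\Isom(\Hyp^n)$, we let $C_*$ be the chain complex of a $\Gamma$-invariant triangulation of $\Hyp^n$. It is a finite free resolution of $\Z$ by left $\Z\Gamma$-modules.
\item Given a ring homomorphism $\Z\Gamma\to\Lambda$, we write $H_*(\Gamma;\Lambda)$ for the left $\Lambda$-module $H_*(\Lambda\otimes_{\Z\Gamma}C_*)$. We say that $\Gamma$ is \emph{$k$-acyclic over $\Lambda$} if it vanishes in degrees $\leq k$. Equivalently, there is a \emph{partial contraction}, that is, a $\Lambda$-linear map $h$ of degree $1$ with $\partial h+h\partial=1$ in degrees $\leq k$. This property passes to any ring receiving a homomorphism from $\Lambda$.
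\item For a set $\Sigma$ of square matrices over a ring $R$, we write $R[\Sigma^{-1}]$ for the universal localization.
\item For a totally geodesic subspace $Y\subset\Hyp^n$, we write $\Gamma_Y$ for its stabilizer. We call $Y$ \emph{periodic} if $\Gamma_Y$ acts cocompactly on it, or equivalently if its $\Gamma$-orbit is locally finite. The common stabilizer of finitely many periodic subspaces acts cocompactly on their intersection.
\end{itemize}

\begin{setup}\label{setup}
A torsion-free cocompact lattice $\Gamma\subset\Isom(\Hyp^n)$, $n\geq 2$, is \emph{standard} if the following hold.
\begin{enumerate}
\item It is RFRS and embeds in a finitely generated right-angled Artin group.
\item Every quasiconvex subgroup is a retract of a finite index subgroup.
\item The periodic hyperplanes are dense in the space of hyperplanes.
\end{enumerate}
\end{setup}

Every cocompact arithmetic lattice of simplest type has a standard subgroup of finite index. Indeed, (1) and (2) hold virtually by \cite{BHW,HW,Ag}, and (3) holds because the hyperplanes defined over the ground field are periodic. Such lattices exist in all dimensions.

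Finite index subgroups of a standard lattice are standard. So is $\Gamma_Y\subset\Isom(Y)$, for a periodic subspace $Y$ of dimension at least $2$. Here (1) and (2) are inherited by quasiconvex subgroups, and (3) follows by intersecting $Y$ with periodic hyperplanes.

\subsection{Independent Hyperplanes}
The next lemma is the source of the independence mentioned in the introduction.

\begin{lemma}\label{lem:hyperplanes}
Let $\Gamma$ be standard and let $\alpha:\Gamma\to\Z^r$ be a homomorphism. There are a locally finite $\Gamma$-invariant set $\mathcal H$ of hyperplanes, a number $\rho>0$, and a normal subgroup $\Gamma'\subset\Gamma$ of finite index with the following property. Every geodesic segment of length $\rho$ meets hyperplanes $H_0,\ldots,H_r\in\mathcal H$ for which there exist homomorphisms $\beta_0,\ldots,\beta_r:\Gamma'\to\Z^r$ with
\[
\beta_s=\alpha\ \text{ on }\Gamma'_{H_s},\qquad \beta_s=0\ \text{ on }\Gamma'_{H_{s'}}\text{ for }s'\neq s.
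\]
\end{lemma}

\begin{proof}
Every open segment of length $1$ is crossed by a periodic hyperplane at an angle greater than $\pi/4$, and this is an open condition on the segment. By cocompactness, finitely many orbits of hyperplanes suffice for all segments. Let $\mathcal H$ be their union. Two hyperplanes which cross a geodesic at angles greater than $\pi/4$, at points sufficiently far apart, have disjoint closures in $\Hyp^n\cup\partial\Hyp^n$. So, for $\rho$ large, every segment of length $\rho$ meets hyperplanes $H_0,\ldots,H_r\in\mathcal H$ with pairwise disjoint closures. Only finitely many $\Gamma$-orbits of tuples arise in this way.

Fix such a tuple. The groups $\Gamma_{H_s}$ are residually finite and convex cocompact, with disjoint limit sets. By the combination theorem (see \cite{BC}), they have finite index subgroups $G_s$ which generate a quasiconvex free product $G=G_0*\cdots*G_r$. Choose a retraction of a finite index subgroup of $\Gamma$ onto $G$. Let $\beta_s$ be its composite with the homomorphism $G\to\Z^r$ which is $\alpha$ on $G_s$ and zero on the other factors.

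Each $G_s$ is a virtual retract of the residually finite group $\Gamma$, hence separable. So any sufficiently small finite index subgroup $\Gamma'$ lies in the domain of the $\beta_s$ and satisfies $\Gamma'_{H_s}\subset G_s$ for all $s$. Choose a normal $\Gamma'$ which works for one tuple in each orbit. Since $\alpha$ is invariant under conjugation, conjugating the $\beta_s$ deals with the remaining tuples.
\end{proof}

\section{Division Rings and Novikov Rings}
Throughout this section $\Gamma$ is standard. As a subgroup of a right-angled Artin group it is bi-orderable, and it is poly-free by \cite{HS}.

\subsection{Hughes-Free Division Rings}
Fix a bi-order on $\Gamma$. For a subgroup $G\subset\Gamma$, let $\D_G=\D_G^{\F}$ be the division closure of $\F G$ in the Malcev--Neumann division ring $\F((\Gamma))$. Its elements are series supported on $G$, so
\begin{equation}\label{eq:indep}
\text{elements of distinct cosets $Gg$ are left linearly independent over $\D_G$.}
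\end{equation}
In particular, $\D_G$ is a Hughes-free division ring of fractions of $\F G$. By Hughes \cite{Hu}, a crossed product of a division ring with a locally indicable group has at most one such ring of fractions. Thus $\D_G$ is the ring appearing in the introduction.

For a normal subgroup $G\subset\Gamma$, we put
\[
\Lambda_G:=\sum_{g\in\Gamma}\D_G\,g\ \subset\ \D_\Gamma .
\]
By \eqref{eq:indep}, this is the crossed product $\D_G*(\Gamma/G)=\D_G\otimes_{\F G}\F\Gamma$. If $\Gamma/G$ is finite, then it is a finite-dimensional domain over $\D_G$, so it equals $\D_\Gamma$. If $\Gamma/G$ is free abelian, then it is a noetherian domain whose Ore ring of fractions is $\D_\Gamma$. The same remarks apply to any pair of subgroups $G\triangleleft G'$ with finite or finitely generated free abelian quotient.

\begin{lemma}\label{lem:universal}
Let $G\subset\Gamma$, and let $\Sigma$ be the set of square matrices over $\F G$ which are invertible over $\D_G$. Then $\D_G=\F G[\Sigma^{-1}]$. If $G$ is normal, then $\Lambda_G=\F\Gamma[\Sigma^{-1}]$.
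\end{lemma}

\begin{proof}
The second assertion follows from the first, because $\Sigma$ is invariant under conjugation and the two rings then have the same universal property.

For the first, we induct on the poly-free length of $G$. Choose $G_0\triangleleft G$ of smaller length with $G/G_0$ free, and let $\Sigma_0$ be the corresponding set of matrices. Then $\F G[\Sigma_0^{-1}]=\D_{G_0}*(G/G_0)$. This ring is a fir, so its localization at all full matrices is a division ring \cite[Chapter~7]{Co}. That division ring is Hughes-free by \cite{Le} (see also \cite[Corollary~1.3]{JZ}). By \eqref{eq:indep}, $\D_G$ is also a Hughes-free ring of fractions of $\D_{G_0}*(G/G_0)$, so the two agree.

By Cramer's rule, every square matrix over $\F G[\Sigma_0^{-1}]$ is stably associated to a square matrix over $\F G$. Hence $\D_G$ is the localization of $\F G$ at a subset of $\Sigma$. The remaining elements of $\Sigma$ are already invertible there.
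\end{proof}

\subsection{A $p$-adic Lift}
Fix a prime $p$ and a subgroup $K\subset\Gamma$. Let $\Sigma_p$ be the set of square matrices over $\Z K$ which become invertible over $\D_K^{\F_p}$. We define $\cO_K$ to be the $p$-adic completion of $\Z K[\Sigma_p^{-1}]$, so that
\[
\cO_K/p^b=(\Z/p^b)K[\Sigma_p^{-1}]\qquad(b\geq 1).
\]

\begin{lemma}\label{lem:lift}
The ring $\cO_K$ has no $p$-torsion, and $\cO_K/p=\D_K^{\F_p}$. The ring $\cO_K[1/p]$ is a division ring, in which the division closure of $\Q K$ is $\D_K^{\Q}$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:universal} identifies $\cO_K/p$. Since $\cO_K$ is complete and $\cO_K/p$ is a division ring, every nonzero element of $\cO_K$ is a power of $p$ times a unit. The matrices in $\Sigma_p$ are invertible over $\F_p((K))$, and hence over $(\Z/p^b)((K))$. So $\cO_K$ maps to the latter ring for every $b$, and $p$ is not nilpotent in $\cO_K$. It follows that $\cO_K$ has no $p$-torsion and that $\cO_K[1/p]$ is a division ring.

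For $G\subset K$, the natural map $\cO_G\to\cO_K$ identifies $\cO_G[1/p]$ with a division subring of $\cO_K[1/p]$ containing the image of $\Q G$. Suppose that elements of distinct cosets $Gg\subset K$ satisfied a nontrivial linear relation over this subring. We could scale it by a power of $p$ and reduce it to a nontrivial relation over $\D_G^{\F_p}$, contradicting \eqref{eq:indep}. Thus $\Q K$ embeds, and its division closure is Hughes-free. By Hughes' theorem it is $\D_K^\Q$.
\end{proof}

\subsection{Novikov Rings}
Let $R$ be a commutative ring, $\Gamma'\subset\Gamma$ a finite index subgroup, and $\psi:\Gamma'\to\R$ a homomorphism. The Novikov ring $\widehat{R\Gamma'}{}^{\psi}$ consists of the formal sums of elements of $\Gamma'$ which have finitely many terms in $\{\psi\leq t\}$ for each $t$. We put
\[
\widehat{R\Gamma}{}^{\psi}:=\widehat{R\Gamma'}{}^{\psi}\otimes_{R\Gamma'}R\Gamma .
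\]
A square matrix $P$ over $R\Gamma$ is \emph{$\psi$-invertible} if right multiplication by $P$ is bijective on row vectors over $\widehat{R\Gamma}{}^{\psi}$. This is unchanged if we shrink $\Gamma'$. It is an open condition on $\psi\in H^1(\Gamma';\R)$, as one sees by truncating the inverse. We use the following theorem, due to Kielak over $\Q$ and extended to all fields by Jaikin-Zapirain and Fisher. We state it only for two-term complexes.

\begin{theorem}[{\cite[Theorem~5.2]{Ki}, \cite[Appendix]{JZ}, \cite{Fi}}]\label{thm:kielak}
Let $P$ be a square matrix over $\F\Gamma$ which is invertible over $\D_\Gamma$. There are a finite index subgroup $\Gamma'$ and an open set $O=-O\subset H^1(\Gamma';\R)$, whose closure contains $H^1(\Gamma;\R)$, such that $P$ is $\psi$-invertible for all $\psi\in O$.
\end{theorem}

\begin{corollary}\label{cor:kielak}
Suppose we are given finitely many square matrices $P_i$ over $R_i\Gamma$, where each $R_i$ is $\Q$ or of the form $\Z/p^b$. Suppose that each $P_i$ becomes invertible over $\D_\Gamma^{\F}$, for $\F$ the residue field of $R_i$. Then there are a finite index subgroup $\Gamma'$ and a homomorphism $\psi:\Gamma'\to\Z$ such that every $P_i$ is both $\psi$-invertible and $(-\psi)$-invertible.
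\end{corollary}

\begin{proof}
Invertibility can be tested modulo a nilpotent ideal, so we may take each $R_i$ to be a field. Suppose that $(\Gamma',\psi)$ works for $P_1,\ldots,P_{i-1}$. Apply Theorem \ref{thm:kielak} to $P_i$, viewed as a matrix over $R_i\Gamma'$. On a smaller subgroup, we obtain characters arbitrarily close to $\psi$ which work for $P_i$. By openness, we can choose one which is rational and still works for the earlier matrices. Finally, clear denominators.
\end{proof}

\section{The Homology of Coabelian Subgroups}
Our aim in this section is the following.

\begin{theorem}\label{thm:vanishing}
Let $\Gamma\subset\Isom(\Hyp^n)$ be standard, let $\alpha:\Gamma\to\Z^r$ be a homomorphism, and put $K=\ker\alpha$. Then $H_j(K;\D_K)=0$ for $j\leq k$.
\end{theorem}

By Shapiro's lemma, $H_j(K;\D_K)=H_j(\Gamma;\Lambda_K)$, and this group is unchanged if we replace $\Gamma$ by a normal subgroup $\Gamma'$ of finite index and $K$ by $K\cap\Gamma'$. We argue by induction on $n$. For $n=2,3$ we have $k=0$, and $H_0(K;\D_K)=0$ because $K\neq 1$. From now on we assume that $n\geq 4$ and that the theorem holds in lower dimensions.

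\subsection{Reduction to Hyperplanes}

\begin{lemma}\label{lem:generate}
Let $\mathcal A$ be a locally finite $\Gamma$-invariant set of hyperplanes, all of whose complementary regions are bounded. Then $H_j(\Gamma;\Lambda_K)=0$ for $j<k$, and $H_k(\Gamma;\Lambda_K)$ is the sum of the images of the modules $H_k(\Gamma_H;\Lambda_K)$ for $H\in\mathcal A$. If $n$ is odd, these modules vanish.
\end{lemma}

\begin{proof}
Let $W$ be the union of the hyperplanes in $\mathcal A$. The closures of the complementary regions are compact convex polytopes, so $\Hyp^n$ is obtained from $W$ by attaching $n$-cells. Hence $H_j(\Gamma\backslash W;\Lambda_K)\to H_j(\Gamma;\Lambda_K)$ is onto for $j<n$. The cover of $W$ by hyperplanes gives a Mayer--Vietoris spectral sequence
\[
E^1_{i,j}=\bigoplus_{\tau}H_j(\Gamma_\tau;\Lambda_K)\ \Longrightarrow\ H_{i+j}(\Gamma\backslash W;\Lambda_K).
\]
Here $\tau$ runs over the $\Gamma$-orbits of ordered $(i+1)$-tuples in $\mathcal A$ with nonempty intersection $Y_\tau$, and $\Gamma_\tau$ is the common stabilizer.

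Suppose that $i+j\leq k$. Then $n>\dim Y_\tau\geq n-i-1\geq 2$, and $\Gamma_\tau$ is a standard lattice in $\Isom(Y_\tau)$. The ring $\Lambda_K$ contains the corresponding ring for $K\cap\Gamma_\tau\subset\Gamma_\tau$. By induction, $E^1_{i,j}=0$ whenever $j\leq k(n-i-1)$. Now
\[
k(n-i-1)+i=\lfloor (n+i-1)/2\rfloor-1 .
\]
This is at least $k$, unless $i=0$ and $n$ is even, in which case it is $k-1$. So the only term of total degree $\leq k$ which can be nonzero is $E^1_{0,k}$, with $n$ even.
\end{proof}

\subsection{The Proof of Theorem \ref{thm:vanishing}}
We need the following elimination lemma; compare \cite{BrG}.

\begin{lemma}\label{lem:growth}
Let $D*A$ be a crossed product of a division ring with a finitely generated free abelian group. Let $A_0,\ldots,A_r\subset A$ be subgroups whose sum is direct, and let $A'\subset A$ be a subgroup such that $A/A'$ has rank at most $r$. Let $y$ be an element of a left $D*A$-module which, for each $s$, is killed by a nonzero element $a_s\in D*A_s$. Then $y$ is killed by a nonzero element of $D*A'$.
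\end{lemma}

\begin{proof}
If some $A_s$ is zero then $y=0$, so we exclude this. After replacing $A$ by a subgroup of finite index, we may assume that $A=\Z^m$ and that the $A_s$ are spanned by disjoint sets of basis vectors. Write $t^u$ for the unit of $D*A$ attached to $u\in A$. For a finite set $\Phi\subset A$, let $v(\Phi)$ be the dimension over $D$ of $\sum_{u\in\Phi}Dt^uy$. This is invariant under translation of $\Phi$.

Multiplying on the left by a monomial, we may assume that $a_s$ is supported in $A_s\cap\N^m$. Let $u_s$ be its leading exponent for the degree-lexicographic order on $\N^m$. If $u\in u_s+\N^m$, then the relation $t^{u-u_s}a_sy=0$ expresses $t^uy$ as a $D$-linear combination of the $t^{u'}y$ with $u'\in\N^m$ and $u'<u$. If instead $u\in\N^m$ lies in none of the sets $u_s+\N^m$, then for each $s$ one of the $A_s$-coordinates of $u$ is smaller than the corresponding coordinate of $u_s$. This bounds $r+1$ different coordinates of $u$. Therefore
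\[
v([-T,T]^m)=v([0,2T]^m)=O(T^{m-r-1}).
\]
On the other hand, $A'\cap[-T,T]^m$ has at least $cT^{m-r}$ elements, for some $c>0$. So the elements $t^uy$ with $u\in A'$ are linearly dependent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Choose $\mathcal H$, $\rho$ and $\Gamma'$ as in Lemma \ref{lem:hyperplanes}, and replace $\Gamma$ by $\Gamma'$. The complementary regions of $\mathcal H$ are convex and contain no segment of length $\rho$, so they are bounded. By Lemma \ref{lem:generate}, it remains to show that $H_k(\Gamma;\Lambda_K)=0$ when $n$ is even.

Suppose not. This module is finitely generated, since $\Lambda_K$ is noetherian, so it has a simple quotient $S$. Let $\mathcal A\subset\mathcal H$ be the set of hyperplanes $H$ for which $H_k(\Gamma_H;\Lambda_K)\to S$ is zero. This set is $\Gamma$-invariant. By Lemma \ref{lem:generate}, it has an unbounded complementary region, and that region contains a segment of length $\rho$. Lemma \ref{lem:hyperplanes} gives hyperplanes $H_0,\ldots,H_r$ meeting this segment, together with homomorphisms $\beta_0,\ldots,\beta_r$. No $H_s$ lies in $\mathcal A$, so each map
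\begin{equation}\label{eq:onto}
H_k(\Gamma_{H_s};\Lambda_K)\longrightarrow S
\end{equation}
is onto. Consider the homomorphism
\[
\beta:=\Big(\beta_0,\ldots,\beta_r,\ \alpha-\sum_s\beta_s\Big):\Gamma\longrightarrow(\Z^r)^{r+2},
\]
and put
\[
K'=\ker\beta,\qquad D=\D_{K'},\qquad A=\beta(\Gamma),\qquad A_s=\beta(\Gamma_{H_s}),\qquad A'=\beta(K).
\]
The group $A_s$ lies in the $s$th factor, so the sum of the $A_s$ is direct. Also $K'\subset K$, and $A/A'\simeq\alpha(\Gamma)$ has rank at most $r$. We have $\Lambda_{K'}=D*A\subset\Lambda_K$. Let $S_s\subset S$ be the image of $H_k(\Gamma_{H_s};\Lambda_{K'})$. It is a $\Lambda_{K'}$-submodule.

We first claim that $\bigcap_sS_s\neq 0$. Choose $0\neq x\in S$. By \eqref{eq:onto}, it is represented, for each $s$, by a cycle for $\Gamma_{H_s}$ with coefficients in $\Lambda_K$. Since $\D_K$ is the Ore ring of fractions of $D*A'$, there is a nonzero $b\in D*A'$ which is a common left denominator for all the coefficients of these cycles. Then $y:=bx$ lies in every $S_s$. It is nonzero because $b$ is a unit in $\Lambda_K$.

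Next, we claim that every element of $S_s$ is killed by a nonzero element of $D*A_s$. Put $G_s=\beta^{-1}(A_s)$. The ring $\Lambda_{G_s}$ contains both $\Lambda_{K'}$ and $\D_{\Gamma_{H_s}}$. As $H_s$ has odd dimension, Theorem \ref{thm:chen} gives $H_k(\Gamma_{H_s};\Lambda_{G_s})=0$. So any $k$-cycle $z$ for $\Gamma_{H_s}$ over $\Lambda_{K'}$ equals $\partial w$, for a chain $w$ over $\Lambda_{G_s}$. Since $\D_{G_s}$ is the Ore ring of fractions of $D*A_s$, there is a nonzero $a\in D*A_s$ such that $aw$ has coefficients in $\Lambda_{K'}$. Then $az=\partial(aw)$ is a boundary over $\Lambda_{K'}$, as claimed.

By Lemma \ref{lem:growth}, $y$ is killed by a nonzero element of $D*A'$. Such an element is a unit in $\Lambda_K$, so $y=0$. This is a contradiction.
\end{proof}

\subsection{Integral $p$-adic Coefficients}
Conjugation by $\Gamma$ preserves $\Sigma_p$, so $\cO_K\otimes_{\Z K}\Z\Gamma$ is a crossed product $\cO_K*\alpha(\Gamma)$. It is important that we do not complete this ring: each of its elements involves only finitely many elements of $\alpha(\Gamma)$.

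\begin{corollary}\label{cor:padic}
In the situation of Theorem \ref{thm:vanishing}, the group $\Gamma$ is $k$-acyclic over $\cO_K*\alpha(\Gamma)$ for every prime $p$.
\end{corollary}

\begin{proof}
Call this ring $\Lambda$. By Lemmas \ref{lem:universal} and \ref{lem:lift}, it has no $p$-torsion, $\Lambda/p$ is the ring $\Lambda_K$ for $\F=\F_p$, and $\Lambda[1/p]$ receives a homomorphism from the ring $\Lambda_K$ for $\F=\Q$. So $\Gamma$ is $k$-acyclic over $\Lambda/p$ and over $\Lambda[1/p]$.

Suppose that $j\leq k$ is the lowest degree in which $H_j(\Gamma;\Lambda)\neq 0$. The complex splits below degree $j$, so this module is finitely generated. It vanishes after inverting $p$, so it is killed by a power of $p$. But it is $p$-divisible, because $H_j(\Gamma;\Lambda/p)=0$. Hence it is zero.
\end{proof}

\section{Fibrations over $\Z^N$}

\subsection{Heights and Displacements}
We fix the triangulation defining $C_*$, and keep it when passing to finite index subgroups. A \emph{height} for a homomorphism $\alpha:\Gamma\to\R^r$ is an $\R^r$-valued function $f$ on simplices such that $f(\gamma\sigma)=\alpha(\gamma)+f(\sigma)$. Let $E$ be a linear map between chain groups, with coefficients in a commutative ring $R$, which is equivariant for a finite index subgroup. We put
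\[
\|E\|_f:=\max|f(\tau)-f(\sigma)|,\qquad s_f(E):=\min\big(f(\tau)-f(\sigma)\big),
\]
the second only when $r=1$. Both are taken over the pairs of simplices such that $\tau$ occurs in $E\sigma$, with $\|0\|_f=0$ and $s_f(0)=\infty$. Under composition, $\|\cdot\|_f$ is subadditive and $s_f$ is superadditive.

For a map $h$ of degree $1$ defined on $R\otimes C_{\leq k}$, we put
\[
E(h):=1-\partial h-h\partial .
\]
This is a chain endomorphism of $R\otimes C_{\leq k}$ which preserves the augmentation. A real-valued height $f$ is \emph{$R$-good} if $s_f(E(h))>0$ for some $\Gamma$-equivariant $h$. We use the criterion of Bieri and Renz in the following form.

\begin{theorem}[\cite{BR}]\label{thm:BR}
Let $f$ be a height for $\alpha:\Gamma\to\Q^N$. If $x\cdot f$ is $\Z$-good for every nonzero $x\in\R^N$, then $\alpha(\Gamma)\simeq\Z^N$ and $\ker\alpha$ is of type $\FP_k(\Z)$.
\end{theorem}

Indeed, the powers of $E(h)$ are nonzero and raise $x\cdot f$ by arbitrarily large amounts. So $x\cdot\alpha$ is nonzero, and by \cite{BR} it lies in the invariant $\Sigma^k(\Gamma;\Z)$. Again by \cite{BR}, the kernel is of type $\FP_k$ once this holds for all nonzero characters vanishing on it.

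The results of \S 4 allow us to push chains far in a new direction while moving them only a bounded distance in any given directions. The point of the next statement is that $B$ does not depend on $b$.

\begin{proposition}\label{prop:push}
Let $\Gamma$ be standard, let $f$ be a height for $\alpha:\Gamma\to\Z^r$, and let $c\geq 2$ be an integer. There is a constant $B$ with the following property. Let $R$ be $\Q$ or $\Z/c^b$ for some $b\geq 1$. Then there are a finite index subgroup $\Gamma'$, a height $f'$ for a homomorphism $\psi:\Gamma'\to\Z$, and a constant $B'$, such that for each sign $\epsilon$ and each $t>0$ there is a $\Gamma'$-equivariant $h$ over $R$ with
\[
\|h\|_f\leq B,\qquad s_{\epsilon f'}(h)\geq -B',\qquad s_{\epsilon f'}(E(h))\geq t .
\]
\end{proposition}

\begin{proof}
Put $K=\ker\alpha$. By Theorem \ref{thm:vanishing} and Corollary \ref{cor:padic}, we can fix a partial contraction over $\D_K^\Q*\alpha(\Gamma)$, and one over $\cO_K*\alpha(\Gamma)$ for each prime $p\mid c$. These rings are graded by $\alpha(\Gamma)$. The entries of these finitely many matrices involve only degrees in a finite set $\Phi\subset\alpha(\Gamma)$.

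Write $R$ as a product of local rings $R_i$. For each $i$ we obtain, by reduction if $R_i$ is finite, a partial contraction over $R_i\Gamma[\Sigma^{-1}]$ with degrees in $\Phi$. Here $\Sigma$ is the set of square matrices over $R_iK$ which become invertible over $\D_K^{\F}$, for $\F$ the residue field of $R_i$. This ring is the direct limit of the graded rings obtained by inverting finitely many elements of $\Sigma$. Taking a block sum, we find a single $P_i\in\Sigma$ and a partial contraction over $R_i\Gamma[P_i^{-1}]$ with degrees in $\Phi$.

Choose $\Gamma'$ and $\psi$ for the $P_i$ as in Corollary \ref{cor:kielak}, and choose a height $f'$ for $\psi$. The right action of $R_i\Gamma$ on $\widehat{R_i\Gamma}{}^{\epsilon\psi}$ extends to $R_i\Gamma[P_i^{-1}]$. Right multiplication by $P_i$ respects the decomposition of a formal sum according to the cosets of $K$, and hence so does its inverse. Thus an element of degree $u$ in $R_i\Gamma[P_i^{-1}]$ shifts the value of $\alpha$ by exactly $u$.

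Taking the product over $i$, we obtain a $\Gamma'$-equivariant partial contraction $\hat h$ of $\widehat{R\Gamma}{}^{\epsilon\psi}\otimes_{\Z\Gamma}C_*$. This is the complex of formal sums of simplices with finitely many terms below each value of $\epsilon f'$. The map $\hat h$ changes $f$ by at most a constant $B$, which depends only on $\Phi$ and $f$. There are finitely many $\Gamma'$-orbits of simplices, so $\hat h$ lowers $\epsilon f'$ by at most a constant $B'$. Let $h$ be obtained from $\hat h$ by discarding the terms which raise $\epsilon f'$ by more than $t+\|\partial\|_{f'}$. Then $h$ takes values in finite chains, and $E(h)=\partial(\hat h-h)+(\hat h-h)\partial$ raises $\epsilon f'$ by at least $t$.
\end{proof}

We enlarge $B$ by $\|\partial\|_f$ and $B'$ by $\|\partial\|_{f'}$, taking both to be positive. Then the first two bounds also hold for $E(\tilde h)$, whenever $\tilde h$ is a map with the same support as $h$, over any ring.

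\subsection{The Construction of the Fibration}

\begin{theorem}\label{thm:fibering}
Let $\Gamma\subset\Isom(\Hyp^n)$ be standard and let $N\geq 1$. Then a finite index subgroup of $\Gamma$ maps onto $\Z^N$ with kernel of type $\FP_k(\Z)$.
\end{theorem}

\begin{proof}
We will shrink $\Gamma$ finitely many times without changing notation. Heights and equivariant maps which have already been chosen are kept.

\emph{Step 1: rational coefficients.} We construct real-valued heights $f_1,\ldots,f_N$ in turn. The height $f_j$ is obtained from Proposition \ref{prop:push}, with $R=\Q$, applied to $(f_1,\ldots,f_{j-1})$. Put $f=(f_1,\ldots,f_N)$. Let $x\in\R^N$ be nonzero, let $x_j$ be its last nonzero coordinate, and let $\epsilon$ be the sign of $x_j$. The maps $h$ from the $j$th stage satisfy
\[
s_{x\cdot f}(E(h))\geq |x_j|\,t-B|x| .
\]
Taking $t$ large, we see that $x\cdot f$ is $\Q$-good.

For fixed $h$, the function $x\mapsto s_{x\cdot f}(E(h))$ is the minimum of finitely many linear forms. By compactness of the sphere, there are equivariant rational maps $h_1,\ldots,h_m$ and $\delta>0$ such that, for every $x$, some $i$ satisfies $s_{x\cdot f}(E(h_i))\geq\delta|x|$. Let $c\geq 2$ be a common denominator of the $h_i$. For $b\geq 1$, the maps
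\[
G_{i,b}:=c^bE(h_i)^b,\qquad g_{i,b}:=c^bh_i\sum_{l=0}^{b-1}E(h_i)^l
\]
are integral, and on $C_{\leq k}$ they satisfy
\begin{equation}\label{eq:rational}
c^b=G_{i,b}+\partial g_{i,b}+g_{i,b}\partial .
\end{equation}

\emph{Step 2: torsion coefficients.} We construct further heights $f'_1,\ldots,f'_N$ in turn. At the $j$th stage, apply Proposition \ref{prop:push} to $(f,f'_1,\ldots,f'_{j-1})$ and $c$, and call the resulting constant $B_j$. Choose $b_j$ with
\begin{equation}\label{eq:b}
b_j\delta\geq B_j+1 .
\end{equation}
Now take $R=\Z/c^{b_j}$ in the proposition, to obtain the height $f'_j$ and a constant $B'_j$. Put $f'=(f'_1,\ldots,f'_N)$. Finally, choose a rational number $\eta>0$ so small that
\begin{equation}\label{eq:eta}
\eta\big(\|G_{i,b_j}\|_{f'}+B_j+B'_j\big)<1\qquad\text{for all }i,j.
\end{equation}

\emph{Step 3: integral coefficients.} The function $f+\eta f'$ is a height for a homomorphism $\Gamma\to\Q^N$. By Theorem \ref{thm:BR}, it suffices to show that $u:=x\cdot(f+\eta f')$ is $\Z$-good whenever $|x|=1$.

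Let $x_j$ be the last nonzero coordinate of $x$, and let $\epsilon$ be its sign. Choose $i$ with $s_{x\cdot f}(E(h_i))\geq\delta$, and abbreviate $b=b_j$, $G=G_{i,b}$ and $g=g_{i,b}$. For $t>0$, take the map over $\Z/c^b$ provided at the $j$th stage of Step 2, and lift it to an equivariant integral map $h$ with the same support. Let $E'$ consist of the terms of $E(h)$ which raise $\epsilon f'_j$ by at least $t$. The other terms vanish modulo $c^b$, so
\[
E(h)=E'+c^bF
\]
with $F$ integral. Both $E'$ and $F$ change $(f,f'_1,\ldots,f'_{j-1})$ by at most $B_j$, and $s_{\epsilon f'_j}(F)\geq -B'_j$. Using \eqref{eq:rational}, we compute
\begin{equation}\label{eq:three}
E(h+gF)=E'+GF+g(\partial F-F\partial).
\end{equation}

We estimate the three terms. For the first,
\[
s_u(E')\geq\eta|x_j|\,t-(1+\eta)B_j,
\]
which tends to infinity with $t$. For the third, note that $E(h)$ commutes with $\partial$, so that $c^b(\partial F-F\partial)=E'\partial-\partial E'$. Hence
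\[
s_u\big(g(\partial F-F\partial)\big)\geq s_u(g)+s_u(\partial)+s_u(E').
\]
This also tends to infinity, as $g$ does not depend on $t$. For the second term, \eqref{eq:b} and \eqref{eq:eta} give, for every $t$,
\[
s_u(GF)\geq\big(b\delta-\eta\|G\|_{f'}\big)-\big(B_j+\eta B_j+\eta B'_j\big)>0 .
\]
So, for $t$ large, all three terms of \eqref{eq:three} strictly raise $u$. Thus $u$ is $\Z$-good.
\end{proof}

\section{Applications}
In this section $n\geq 4$. By Theorem \ref{thm:fibering}, every standard lattice has an orientation-preserving subgroup $\Gamma$ of finite index which fits in an exact sequence
\[
1\longrightarrow K\longrightarrow\Gamma\longrightarrow\Z^N\longrightarrow 1,
\]
with $N=k+2$ and $K$ of type $\FP_k(\Z)$. We fix such a $\Gamma$. Let $\Omega=\Z_2^N$ be a product of copies of the $2$-adic integers, with Haar measure. The group $\Gamma$ acts on it by translations through $\Z^N$. For a countable $\Gamma$-module $Q$, we write $L^0(\Omega,Q)$ for the $\Gamma$-module of measurable maps $\Omega\to Q$, up to equality almost everywhere.

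\subsection{Homology with Measurable Coefficients}

\begin{proposition}\label{prop:measurable}
For every countable $\Gamma$-module $Q$, we have $H_j(\Gamma;L^0(\Omega,Q))=0$ for $j\leq k$.
\end{proposition}

\begin{proof}
Put $L=L^0(\Omega,Q)$. By the Hochschild--Serre spectral sequence, it suffices to show that $H_i(\Z^N;H_j(K;L))=0$ for $i+j\leq k$. Choose a countable free resolution $P_*$ of $\Z$ over $\Z K$ which is finitely generated in degrees $\leq k$. Since $K$ acts trivially on $\Omega$, we have
\[
L\otimes_KP_j=L^0(\Omega,Q\otimes_KP_j)\qquad(j\leq k).
\]

Suppose first that $j<k$. The functor $L^0(\Omega,-)$ is exact on countable abelian groups, so $H_j(K;L)=L^0(\Omega,Q')$ with $Q'=H_j(K;Q)$. By Poincar\'e duality for $\Z^N$, the group in question is $H^{N-i}(\Z^N;L^0(\Omega,Q'))$, where $N-i\geq 2$. For a free action, this is the cohomology of the orbit equivalence relation with coefficients in $Q'$. Our relation is hyperfinite, and the cohomology of a hyperfinite relation vanishes in degrees $\geq 2$ for all coefficients. Both of these statements on cohomology are due to Feldman--Moore \cite{FM}.

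It remains to show that the coinvariants of $\Z^N$ on $H_k(K;L)$ vanish. Let $Z$ be the group of $k$-cycles in $Q\otimes_KP_*$, so that $H_k(K;L)$ is a quotient of $L^0(\Omega,Z)$. Lift the first two basis vectors $e_1,e_2$ of $\Z^N$ to $\Gamma$, and lift the resulting automorphisms of $K$ to semilinear chain maps of $P_*$. This gives endomorphisms $\tau_1,\tau_2$ of $Z$ such that $e_l$ acts on $H_k(K;L)$ through the operator
\[
(T_lx)(\omega)=\tau_l\,x(\omega-e_l)
\]
on $L^0(\Omega,Z)$.

We now construct a forest. Discard the null set of those $\omega$ which have a coordinate in $\Z$, and let $v$ be the $2$-adic valuation. Put $l(\omega)=1$ if $v(\omega_1)\leq v(\omega_2)$, and $l(\omega)=2$ otherwise. Define the parent of $\omega$ to be $\omega+e_{l(\omega)}$. The quantity $\max(v(\omega_1),v(\omega_2))$ does not decrease on passing to the parent. Suppose its value at $\omega$ is $m$. Then, along any path ending at $\omega$, neither of the first two coordinates is ever divisible by $2^{m+1}$, so the path has fewer than $2^{m+1}$ steps in each direction. Thus every point has finitely many descendants.

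Given $x\in L^0(\Omega,Z)$, we can therefore define $y\in L^0(\Omega,Z)$ recursively by
\[
y(\omega)=x(\omega)+\sum_{\omega'\text{ a child of }\omega}\tau_{l(\omega')}\,y(\omega').
\]
Let $y_l$ be equal to $y$ where $l(\omega)=l$, and zero elsewhere. Then $x=(1-T_1)y_1+(1-T_2)y_2$, so $x$ vanishes in the coinvariants.
\end{proof}

\subsection{The Ergodic Dimension}
We now carry out the construction of Eilenberg--Ganea \cite{EG} in families.

\begin{proposition}\label{prop:complex}
There is a measurable $\Gamma$-equivariant family $(X_\omega)_{\omega\in\Omega}$ of countable $d$-dimensional simplicial complexes which are acyclic over $\Z$, and on each of which $K$ acts freely. If $n\geq 5$, they are contractible.
\end{proposition}

\begin{proof}
Let $Z_j\subset C_j$ be the group of $j$-cycles. By Poincar\'e duality for $\Gamma$ and Proposition \ref{prop:measurable},
\[
H^{d+1}(\Gamma;L^0(\Omega,Z_d))\simeq H_k(\Gamma;L^0(\Omega,Z_d))=0 .
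\]
Hence the cocycle $\partial:C_{d+1}\to Z_d\subset L^0(\Omega,Z_d)$ is a coboundary. As $\partial C_{d+1}=Z_d$, this gives, off an invariant null set, a measurable family of retractions $\pi_\omega:C_d\to Z_d$ with $\pi_{\gamma\omega}(\gamma x)=\gamma\pi_\omega(x)$. Note that $C_d=Z_d\oplus\ker\pi_\omega$, and that $\partial$ maps $\ker\pi_\omega$ isomorphically onto $Z_{d-1}$.

Let $Y$ be obtained from the $(d-1)$-skeleton of $\Hyp^n$ by attaching at a vertex, equivariantly, one simplicial $(d-1)$-sphere for each pair $(\sigma,i)$, where $\sigma$ is a $d$-simplex and $i\geq 1$. Then $Y$ is $(d-2)$-connected, and $H_{d-1}(Y)=Z_{d-1}\oplus\bigoplus_{i\geq 1}C_d$. Define
\[
\Psi_\omega:\bigoplus_{i\geq 0}C_d\longrightarrow H_{d-1}(Y),\qquad
(x_i)_{i\geq 0}\longmapsto\Big(\partial x_0,\ \big(\pi_\omega x_{i-1}+(1-\pi_\omega)x_i\big)_{i\geq 1}\Big).
\]
By the decomposition of $C_d$ above, this is an isomorphism.

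The group $H_{d-1}(Y)$ is countable, and the Hurewicz map onto it is surjective. For each of its elements, fix a simplicial map from a triangulated $(d-1)$-sphere to $Y$ which represents it, together with a simplicial mapping cone. Let $\sigma$ run over representatives for the $\Gamma$-orbits of $d$-simplices, and let $i\geq 0$. Over the point $\omega$, attach to $Y$ the chosen cone for the class $\Psi_\omega(\sigma,i)$. Over $\gamma\omega$, attach the $\gamma$-translate of this cone as the cell labelled $(\gamma\sigma,i)$. This defines a measurable equivariant family $X_\omega$, with a free action of $K$ on each member.

The boundary map $H_d(X_\omega,Y)\to H_{d-1}(Y)$ is $\Psi_\omega$, so $X_\omega$ is acyclic. If $n\geq 5$ then $d\geq 3$. In that case $X_\omega$ is simply connected, and hence contractible.
\end{proof}

\begin{theorem}\label{thm:ergdim}
For $n\geq 2$ and $n\neq 4$, every lattice in $\Isom(\Hyp^n)$ has ergodic dimension $\lceil n/2\rceil$.
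\end{theorem}

\begin{proof}
All these lattices are measure equivalent, so by \cite{Ga} we may use a different one for each bound.

For the upper bound with $n=2,3$, take a torsion-free non-uniform lattice. It has a classifying space of dimension $n-1=\lceil n/2\rceil$. For $n\geq 5$, take $\Gamma$ as above, and pull back the family of Proposition \ref{prop:complex} to the product of $\Omega$ with a Bernoulli shift of $\Gamma$, on which the action is essentially free.

For the lower bound, recall from \cite{Do} that a closed hyperbolic $n$-manifold has $b^{(2)}_j\neq 0$ exactly when $2j=n$. If $n$ is even, the first part of Theorem \ref{thm:lower} applies. If $n=2m+1$, take a standard lattice $\Gamma$ and a periodic hyperplane $H$. Then $b^{(2)}_m(\Gamma_H)\neq 0$ and $b^{(2)}_m(\Gamma)=0$. By the second part of Theorem \ref{thm:lower}, the ergodic dimension of $\Gamma$ exceeds $m$.
\end{proof}

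\begin{corollary}\label{cor:cover}
For $n\geq 5$, the $\Z^N$-cover $K\backslash\Hyp^n$ of $\Gamma\backslash\Hyp^n$ is homotopy equivalent to a complex of dimension $\lceil n/2\rceil$. For $n=4$, the group $K$ has cohomological dimension at most $2$ over $\Z$.
\end{corollary}

\begin{proof}
Fix one $\omega$ in Proposition \ref{prop:complex}. For $n\geq 5$, both $K\backslash X_\omega$ and $K\backslash\Hyp^n$ are classifying spaces for $K$. For $n=4$, the chain complex of $X_\omega$ is a free resolution of $\Z$ over $\Z K$ of length $2$.
\end{proof}

\end{document}
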